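\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\I}{\mathcal I}
\newcommand{\HJ}{\mathrm{HJ}}

\title{Intervals in the Hales--Jewett theorem over larger alphabets,\\
and new lower bounds for Hales--Jewett numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\I(m,r)$ be the least $q$ such that, for large $n$, every $r$-colouring of
$[m]^n$ contains a monochromatic combinatorial line whose wildcard set is a union
of at most $q$ intervals. It is known that $\I(3,r)\in\{r-1,r\}$, and Conlon and
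Kam\v{c}ev asked whether a larger alphabet can force more than $cr$ intervals for
some $c>1$. We prove that $\I(m,r)\ge\exp(c_m(\log r)^{m-2})$ for every $m\ge4$,
that $\I(4,r)$ is quasipolynomial in $r$, and that
$\I(m,2)\ge\exp\exp(m^{1/2-o(1)})$. These results also improve the known lower
bounds for the Hales--Jewett numbers themselves, both for a fixed alphabet of size
at least four and for a fixed number of colours.
\end{abstract}

\section{Introduction}

Let $\ell$ be a word of length $n$ over $[m]\cup\{*\}$ with at least one $*$, and
let $\ell(b)$ be obtained by replacing every $*$ by $b$. The set
$\{\ell(1),\dots,\ell(m)\}$ is a \emph{combinatorial line}, and the positions of
$*$ form its \emph{wildcard set}. By the Hales--Jewett theorem~\cite{HJ} there is a
least $n=\HJ(m,r)$ such that every $r$-colouring of $[m]^n$ contains a
monochromatic line. Following~\cite{KS}, let $\I(m,r)$ be the least $q$ such that,
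for all sufficiently large $n$, every $r$-colouring of $[m]^n$ contains a
monochromatic line whose wildcard set is a union of at most $q$ intervals.
Logarithms are natural unless a base is shown.

\subsection*{Previous results}

Conlon and Kam\v{c}ev~\cite{CK} observed that Shelah's proof~\cite{Sh} gives
\begin{equation}\label{eq:shelah}
\I(m,r)\le \HJ(m-1,r),
\end{equation}
and they proved that $\I(3,r)=r$ for odd $r$. Leader and R\"aty~\cite{LR} showed
that $\I(3,2)=1$, and Kam\v{c}ev and Spiegel~\cite{KS} showed that $\I(3,r)=r-1$ for
all even $r$. This settles the case of three letters.

For $m\ge4$, the only bounds we know of in the literature are \eqref{eq:shelah} and
the linear bound $\I(m,r)\ge\I(3,r)$. Conlon and Kam\v{c}ev
\cite[Question~3.1]{CK} asked whether $\I(m,r)>cr$ for some $m\ge4$, $r\ge2$ and
$c>1$. For $m=4$ the known upper bound is doubly exponential: Conlon~\cite{Co}
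proved $\HJ(3,r)\le 2^{2^{Cr}}$, and Mouhib~\cite{Mo} sharpened this to
$\HJ(3,r)<r^{2^r}$.

For the Hales--Jewett numbers, the best asymptotic lower bounds we know of are, up
to the constants in the exponents, those inherited from van der Waerden numbers. For
fixed $k\ge3$, the constructions of Behrend~\cite{Be} and Rankin~\cite{Ra} give
\begin{equation}\label{eq:rankin}
\HJ(k,r)\ge\exp\bigl(c_k(\log r)^{\lceil\log_2k\rceil}\bigr);
\end{equation}
see also \cite{Po,HPSSS}. For fixed $r$, Fox and Hunter~\cite{FH} proved
superexponential growth in $k$ when $r\ge3$. The van der Waerden bound in a recent
preprint of OpenAI~\cite{OA} gives, for large $k$ and all $r\ge2$,
\begin{equation}\label{eq:superexp}
\HJ(k,r)\ge r^{ck\log k}.
\end{equation}

\subsection*{New results}

Our first theorem answers the question of Conlon and Kam\v{c}ev for every $m\ge4$,
with a superpolynomial bound.

\begin{theorem}\label{thm:fixed}
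For every $m\ge4$ there is $c_m>0$ such that, for all $r\ge2$,
\[
\I(m,r)\ge\exp\bigl(c_m(\log r)^{m-2}\bigr).
\]
\end{theorem}

For four letters, quasipolynomial growth is the truth.

\begin{theorem}\label{thm:four}
There are $c,C>0$ such that, for all $r\ge2$,
\[
\exp\bigl(c(\log r)^2\bigr)\le\I(4,r)\le\exp\bigl(C(\log r)^{600}\bigr).
\]
\end{theorem}

When the alphabet grows, two colours already force very many intervals.

\begin{theorem}\label{thm:large}
There are $c>0$ and $m_0$ such that the following hold for all $m\ge m_0$.
\begin{enumerate}
\item[(a)] For all $r\ge2$, we have
$\I(m,r)\ge r^{\exp(c\sqrt m/(\log m)^{3/2})}$.
\item[(b)] For all $r\ge2^m$, we have $\I(m,r)\ge r^{\exp(cm)}$.
\end{enumerate}
\end{theorem}

By \eqref{eq:shelah}, the lower bounds pass to the Hales--Jewett numbers.

\begin{corollary}\label{cor:HJ}
For every $k\ge3$ there is $c_k>0$ such that
$\HJ(k,r)\ge\exp(c_k(\log r)^{k-1})$ for all $r\ge2$. There is also an absolute
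$c>0$ such that, for all large $k$ and all $r\ge2$,
\[
\HJ(k,r)\ge r^{\exp(c\sqrt k/(\log k)^{3/2})}.
\]
\end{corollary}

The first bound improves the exponent in \eqref{eq:rankin} for every $k\ge4$. The
second replaces $ck\log k$ in \eqref{eq:superexp} by $\exp(k^{1/2-o(1)})$. We do not
obtain new bounds for van der Waerden numbers, and we do not decide when
\eqref{eq:shelah} is strict \cite[Question~3.2]{CK}.

Section~\ref{sec:transfer} reduces the lower bounds to colouring $\Z^k$ without
small monochromatic corners. Sections~\ref{sec:fixed} and~\ref{sec:large} construct
such colourings, and Section~\ref{sec:four} proves the upper bound. The only deep
result we use is the corners theorem of~\cite{JLLOS}, which is needed only for that
upper bound.

\section{From corners to intervals}\label{sec:transfer}

A \emph{corner of size $s\neq0$} in $\Z^k$, or in $\Z_N^k$, is a set
\[
\{x+se_1,\dots,x+se_k\},
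\]
where $e_1,\dots,e_k$ is the standard basis. The point $x$ is not included. Let
$G(k,r)$ be the least $q$ such that every $r$-colouring of $\Z^k$ has a
monochromatic corner of some size $s\in[q]$. Sending a word to its vector of letter
counts maps lines to corners, so $G(k,r)\le\HJ(k,r)$ is finite.

Both $G$ and $\I$ are non-decreasing in $r$. Also $\I(m+1,r)\ge\I(m,r)$, because
replacing the letter $m+1$ by $m$ maps each line onto a line with the same wildcard
set.

The colouring in~\cite{CK} counts runs of equal letters. We count which letters
follow which.

\begin{proposition}\label{prop:transfer}
For all $k\ge2$ and $r\ge1$,
\[
\text{\rm(a)}\quad \I(k+1,r^{k+1})\ge G(k,r),
\qquad\qquad
\text{\rm(b)}\quad \I(2k,r)\ge G(k,r).
\]
\end{proposition}

\begin{proof}
Fix $\chi:\Z^k\to\Z_r$ with no monochromatic corner of size $1\le s<G(k,r)$, and let
$n$ be arbitrary. Give every word $w_1\dots w_n$ an extra fixed letter $w_0=1$. Then
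every maximal interval of a wildcard set is immediately preceded by a fixed letter.
In each part we define a colouring in which the wildcard set of every monochromatic
line has at least $G(k,r)$ maximal intervals.

(a) For $a\in[k+1]$ define $v_a(w)\in\Z^{[k+1]\setminus\{a\}}\cong\Z^k$ by
\[
v_a(w)_b=\#\{j\in[n]:w_{j-1}=a,\ w_j=b\}\qquad(b\ne a).
\]
Colour $w$ by $(\chi(v_1(w)),\dots,\chi(v_{k+1}(w)))$.

Let $\ell$ be a monochromatic line. Choose a letter $a$ that precedes some maximal
wildcard interval, and let $s\ge1$ be the number of maximal wildcard intervals
preceded by $a$. For $b\ne a$, the occurrences of $a$ in $\ell(b)$ are exactly the
fixed occurrences of $a$, and exactly $s$ of these are followed by a wildcard. Hence
\[
v_a(\ell(b))=x+se_b\qquad(b\ne a),
\]
with $x$ independent of $b$. These $k$ points form a $\chi$-monochromatic corner, so
$s\ge G(k,r)$.

(b) Split the alphabet into two sets $A,B$ of size $k$. Define $v_A(w)\in\Z^B$ and
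$v_B(w)\in\Z^A$ by
\[
v_A(w)_b=\#\{j\in[n]:w_{j-1}\in A,\ w_j=b\},\qquad
v_B(w)_a=\#\{j\in[n]:w_{j-1}\in B,\ w_j=a\}.
\]
Colour $w$ by $\chi(v_A(w))+\chi(v_B(w))\in\Z_r$.

Let $\ell$ be a monochromatic line. Exchanging the names of $A$ and $B$ if
necessary, we may assume that the number $s$ of maximal wildcard intervals preceded
by a letter of $A$ is positive. As $b$ ranges over $B$, neither the positions nor
the values of the letters of $A$ in $\ell(b)$ change. So $v_B(\ell(b))$ is
independent of $b\in B$, while $v_A(\ell(b))=x+se_b$ with $x$ independent of
$b\in B$. This corner is therefore $\chi$-monochromatic, and $s\ge G(k,r)$.
\end{proof}

\section{A fixed alphabet}\label{sec:fixed}

Call a colouring of $\Z^k$ \emph{$N$-free} if it has no monochromatic corner of size
$s$ with $0<|s|<N$.

We replace integers by digit vectors, as Behrend~\cite{Be} and Rankin~\cite{Ra} do,
and we record carries, as in the protocols of \cite{LS,HPSSS}. Rankin's recursion
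uses squared lengths, and each round roughly doubles the number of points needed. We
also use the inner products between different coordinates, and then each round needs
only one more point.

\begin{lemma}\label{lem:gram}
Let $k\ge3$, $M\ge2$ and $D\ge1$ be integers. If $\Z^{k-1}$ has a $DM^2$-free
colouring $\chi$ with $R$ colours, then $\Z^k$ has an $M^D$-free colouring with at
most $k^DR^k$ colours.
\end{lemma}

\begin{proof}
For $t\in\Z$, let $d(t)\in\{0,\dots,M-1\}^D$ be the vector of base-$M$ digits of
$t\bmod M^D$. For $y\in\Z^k$ put
\[
\sigma(y)=\sum_{l=1}^kd(y_l),\qquad
\kappa(y)=\lfloor\sigma(y)/M\rfloor\in\{0,\dots,k-1\}^D,
\]
with the floor taken in each coordinate. Define $k$ vectors in $\Z^{k-1}$ by
\[
g_0(y)=\bigl(\|d(y_l)\|^2\bigr)_{l\in[k-1]},\qquad
g_j(y)=\bigl(\langle d(y_j),d(y_l)\rangle\bigr)_{l\in[k]\setminus\{j\}}
\quad(j\in[k-1]).
\]
Colour $y$ by $\bigl(\kappa(y),\chi(g_0(y)),\dots,\chi(g_{k-1}(y))\bigr)$. Suppose
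that the points $y^i=x+se_i$, $i\in[k]$, all have the same colour, where
$0<|s|<M^D$.

We first show that the vectors $\sigma(y^i)$ are equal. Write
$\sigma(y^i)-\sigma(y^{i'})=(\delta_0,\dots,\delta_{D-1})$. Since
$\kappa(y^i)=\kappa(y^{i'})$, we have $|\delta_t|<M$ for all $t$. Since $y^i$ and
$y^{i'}$ have the same coordinate sum, $\sum_t\delta_tM^t\equiv0\pmod{M^D}$. The
first non-zero $\delta_t$ would therefore be divisible by $M$, which is impossible.

Now $\sigma(y^i)=\sigma(x)+d(x_i+s)-d(x_i)$, so the vector
\[
v=d(x_i+s)-d(x_i)
\]
does not depend on $i$. It is non-zero because $M^D\nmid s$. Write $u_i=d(x_i)$. All
entries of $u_i$ and $v$ have absolute value less than $M$.

Fix $j\in[k-1]$. For every $i\in[k]\setminus\{j\}$ we have
\[
g_j(y^i)=g_j(x)+\langle u_j,v\rangle e_i .
\]
These $k-1$ points have the same $\chi$-colour, and $|\langle u_j,v\rangle|<DM^2$.
Since $\chi$ is $DM^2$-free, $\langle u_j,v\rangle=0$. It follows that, for every
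$i\in[k-1]$,
\[
g_0(y^i)=g_0(x)+\bigl(2\langle u_i,v\rangle+\|v\|^2\bigr)e_i=g_0(x)+\|v\|^2e_i .
\]
This is a $\chi$-monochromatic corner of size $0<\|v\|^2<DM^2$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:fixed}
For each $k\ge2$ there is a positive integer $C_k$ such that, for every integer
$D\ge1$, there is a $2^{D^{k-1}}$-free colouring of $\Z^k$ with at most $2^{C_kD}$
colours.
\end{proposition}

\begin{proof}
For $k=2$, colour $y$ by $y_1\bmod 2^D$ and take $C_2=1$. For $k\ge3$, put
$M=2^{D^{k-2}}$. Then $DM^2\le M^3\le2^{(3D)^{k-2}}$. By induction, applied with
$3D$ in place of $D$, there is a $DM^2$-free colouring of $\Z^{k-1}$ with at most
$2^{3C_{k-1}D}$ colours. As $M^D=2^{D^{k-1}}$, Lemma~\ref{lem:gram} gives the claim
with $C_k=k+3kC_{k-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Let $k=m-1$ and $D=\lfloor(\log_2r)/(mC_k)\rfloor$. If $D\ge1$, then
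Propositions~\ref{prop:transfer}(a) and~\ref{prop:fixed} give
\[
\I(m,r)\ge G(k,2^{C_kD})\ge2^{D^{m-2}},
\]
and $D\ge(\log_2r)/(2mC_k)$. For the finitely many remaining values of $r$, use
$\I(m,r)\ge\I(4,2)\ge G(2,2)\ge2$ and decrease $c_m$.
\end{proof}

\begin{remark}
Proposition~\ref{prop:fixed} has two further consequences for fixed $k\ge3$.
Colouring words by their letter counts and taking the largest class gives a
line-free subset of $[k]^n$ of density $\exp(-O_k((\log n)^{1/(k-1)}))$. By the
standard translation of Chandra, Furst and Lipton~\cite{CFL}, the $k$-player
number-on-the-forehead complexity of Exactly-$N$ is $O_k((\log N)^{1/(k-1)})$. The
exponent in the earlier bounds \cite{Po,HPSSS} is $1/\lceil\log_2k\rceil$.
\end{remark}

\section{Four letters}\label{sec:four}

For four letters, the interval problem is equivalent to the corner problem up to a
polynomial change in the number of colours.

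\begin{proposition}\label{prop:four}
For all $r\ge1$, we have $G(3,\lfloor r^{1/4}\rfloor)\le\I(4,r)\le G(3,r)$.
\end{proposition}

\begin{proof}
The lower bound follows from Proposition~\ref{prop:transfer}(a). For the upper
bound, let $q=G(3,r)$. Every $r$-colouring $f$ of $\Z^2$ has a monochromatic triple
\begin{equation}\label{eq:triple}
(i,j),\quad(i+s,j),\quad(i,j+s)
\end{equation}
with $s\in[q]$, as we see by colouring $y\in\Z^3$ with $f(y_1,y_2)$. By compactness
and translation, there is $M$ such that the same holds for every $r$-colouring of
$\{0,\dots,M\}^2$. Take $L$ large in terms of $M,r$, and then $n$ large in terms of
$L,r$. Let $\chi$ be an $r$-colouring of $[4]^n$.

\emph{Step 1.} We make the letters $1$ and $2$ interchangeable, as in~\cite{Sh},
using the Ramsey argument of \cite{LR,KS}. The \emph{contraction} of a word is
obtained by shortening each run of equal letters to one letter. A word in $[4]^n$ is
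determined by its contraction $p$ and its set of break points
$\{j:w_j\ne w_{j+1}\}$, which can be any $(|p|-1)$-subset of $[n-1]$. So for each
$p$, the colouring $\chi$ induces a colouring of these subsets. By Ramsey's theorem,
some set of $3L-1$ points is homogeneous for every contraction $p$ of length at most
$3L$.

These points cut $[n]$ into $3L$ intervals. For $w\in[4]^{3L}$, let $\beta(w)$ be
the word equal to $w_t$ throughout the $t$th interval. Then $\chi(\beta(w))$ depends
only on the contraction of $w$. For $u\in[4]^L$ put
\[
\chi'(u)=\chi\bigl(\beta(1u_12\;1u_22\;\cdots\;1u_L2)\bigr).
\]
Both $112$ and $122$ contract to $12$, so $\chi'$ is unchanged when letters $1$ are
changed to $2$. A $\chi'$-monochromatic line with $s$ wildcard positions gives a
$\chi$-monochromatic line whose wildcard set is a union of $s$ intervals.

\emph{Step 2.} For each $(i,j)\in\{0,\dots,M\}^2$, colour every $(i+j)$-subset $P$
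of $[L]$ by the $\chi'$-colour of the word that has $3$ on the first $i$ elements of
$P$, $4$ on the last $j$ elements of $P$, and $1$ elsewhere. By Ramsey's theorem,
some $Q\subseteq[L]$ of size $2M$ is homogeneous for all these colourings. Let
$f(i,j)$ be the resulting colour, and take an $f$-monochromatic triple
\eqref{eq:triple} with $s\in[q]$. Then $i+s+j\le2M$.

Let $\ell$ have $3^i{*}^s4^j$ on the first $i+s+j$ elements of $Q$, and $1$
elsewhere. The $\chi'$-colours of $\ell(1),\ell(2),\ell(3),\ell(4)$ are
\[
f(i,j),\quad f(i,j),\quad f(i+s,j),\quad f(i,j+s).
\]
So $\ell$ is $\chi'$-monochromatic and has $s\le q$ wildcard positions.
\end{proof}

Jaber, Liu, Lovett, Ostuni and Sawhney \cite[Theorem~1.1]{JLLOS} proved that there
is $c>0$ with the following property. If $\Gamma$ is a finite abelian group and
$A\subseteq\Gamma^2$ contains no triple \eqref{eq:triple} with $s\ne0$, then
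$|A|\le|\Gamma|^2\exp(-c(\log|\Gamma|)^{1/600})$. Deducing a bound for $G(3,r)$ is
standard, and we include the argument.

\begin{proof}[Proof of Theorem~\ref{thm:four}]
The lower bound is Theorem~\ref{thm:fixed}. For the upper bound, it suffices by
Proposition~\ref{prop:four} to show that
$G(3,r)\le M:=\lceil\exp(C'(\log r)^{600})\rceil$ for a large constant $C'$.

Given an $r$-colouring $\chi$ of $\Z^3$, colour $(i,j)\in[M]^2$ by
$\chi(i,j,-i-j)$, and let $A$ be a largest colour class. By averaging, there is
$z\in[2M]^2$ such that $B=A\cap(z-A)$ has size at least
$|A|^2/(4M^2)\ge M^2/(4r^2)$. So $B$ has density at least $1/(16r^2)$ in
$\Z_{2M}^2$, and hence contains a non-trivial triple \eqref{eq:triple} modulo $2M$.
Since $B\subseteq[M]^2$, this is such a triple over $\Z$, with $0<|s|<M$. Since
$B=z-B$, we may assume $s>0$. Then $x=(i,j,-i-j-s)$ gives a $\chi$-monochromatic
corner of size $s$.
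\end{proof}

\section{Large alphabets}\label{sec:large}

We first colour $\Z_N^a$ without monochromatic corners, where $N$ is doubly
exponential in a parameter $k$, and both $a$ and the logarithm of the number of
colours are $O(k\log k)$. We then reduce the number of colours to two by increasing
the dimension.

The first step is in the spirit of Grolmusz's protocol~\cite{Gr}, which exploits a
pattern missing from all columns of the input; see~\cite{ACFN} for corners over
$\mathbb F_2^n$. Here the role of the missing pattern is played by the small set on
which an averaged Riesz product is large. Write $\T=\R/\Z$ and
$\lambda=2\sqrt2/\pi<0.901$.

\begin{lemma}\label{lem:riesz}
For every $k\ge2$ there are continuous functions $\phi:\T^k\to\R$ and
$\Psi:\T^k\to[0,\infty)$ such that
\begin{equation}\label{eq:riesz}
\sum_{i=1}^k\bigl(\phi(z+\tau e_i)-\phi(z)\bigr)
=(1-\cos2\pi\tau)\bigl(1-\Psi(z)\bigr)
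\qquad(z\in\T^k,\ \tau\in\T),
\end{equation}
and $\Pr(\Psi(z)>1/2)\le\sqrt2\,(k+1)\lambda^k$ for uniformly random $z\in\T^k$.
\end{lemma}

\begin{proof}
Write $\omega(u)=\exp(2\pi\sqrt{-1}\,u)$. Let $E$ be the set of
$\varepsilon\in\{-1,0,1\}^k$ with $\sum_i\varepsilon_i=0$, and let $|\varepsilon|$
be the number of non-zero entries of $\varepsilon$. Define
\[
\Psi(z)=\frac1{k+1}\sum_{t=0}^{k}\prod_{i=1}^k
\Bigl(1+\cos2\pi\bigl(z_i+\tfrac t{k+1}\bigr)\Bigr),
\qquad
\phi(z)=\sum_{\varepsilon\in E\setminus\{0\}}
\frac{\omega(\varepsilon\cdot z)}{|\varepsilon|\,2^{|\varepsilon|}}.
\]
Clearly $\Psi\ge0$, and $\phi$ is real because $E=-E$.

Expand the product using $1+\cos2\pi u=1+\frac12\omega(u)+\frac12\omega(-u)$. The
average over $t$ keeps exactly the terms with
$\sum_i\varepsilon_i\equiv0\pmod{k+1}$, that is, those with $\varepsilon\in E$. Thus
\[
\Psi(z)-1=\sum_{\varepsilon\in E\setminus\{0\}}
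2^{-|\varepsilon|}\omega(\varepsilon\cdot z).
\]
Each $\varepsilon\in E$ has equally many entries $1$ and $-1$, so
$\sum_i(\omega(\varepsilon_i\tau)-1)=|\varepsilon|(\cos2\pi\tau-1)$. Applying this to
each term of $\phi$ gives \eqref{eq:riesz}.

Finally, $\int_0^1\sqrt{1+\cos2\pi u}\,du=\lambda$. So the square root of each of
the $k+1$ products defining $\Psi$ has mean $\lambda^k$. By Markov's inequality,
each product exceeds $1/2$ with probability at most $\sqrt2\,\lambda^k$. A union
bound finishes the proof.
\end{proof}

For the rest of the paper, $k$ is sufficiently large and
\[
\nu=\lfloor1.1^k\rfloor,\qquad N=2^\nu.
\]

\begin{lemma}\label{lem:colour}
Let $H$ be a family of at most $4(k+1)$ maps $[a]\to\{0,1,\dots,k\}$. There is a
colouring of $\Z_N^a$ with at most $(a\nu+1)(12k)^{|H|}$ colours with the following
property. If $x\in\Z_N^a$, $s\in\Z_N\setminus\{0\}$, and $X\subseteq[a]$ is mapped
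onto $\{0,\dots,k\}$ by some $h\in H$, then $\{x+se_i:i\in X\}$ is not
monochromatic.
\end{lemma}

\begin{proof}
\emph{Frequencies.} As in~\cite{AR}, choose $\theta_1,\dots,\theta_J\in\Z_N$
independently and uniformly, where $J=8\nu$. For each $s\ne0$, the variables
$\cos(2\pi\theta_js/N)$ have mean zero. By Hoeffding's inequality, their average
exceeds $1/2$ with probability at most $e^{-J/8}<1/N$. So we can fix the $\theta_j$
such that
\begin{equation}\label{eq:bias}
\frac12\le\frac1J\sum_{j=1}^J\bigl(1-\cos(2\pi\theta_js/N)\bigr)\le2
\qquad\text{for all }s\in\Z_N\setminus\{0\}.
\end{equation}
For a shift $\xi\in\T^k$ and a point $y\in\Z_N^k$ define
\[
\Phi_\xi(y)=\frac1J\sum_{j=1}^J\phi(\xi+\theta_jy/N).
\]
Call $\xi$ \emph{good for $y$} if $\Psi(\xi+\theta_jy/N)\le1/2$ for all $j$. In that
case every factor $1-\Psi(\xi+\theta_jy/N)$ lies in $[1/2,1]$. So \eqref{eq:riesz}
and \eqref{eq:bias} give
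\begin{equation}\label{eq:gap}
\frac14\le\sum_{l=1}^k\bigl(\Phi_\xi(y+se_l)-\Phi_\xi(y)\bigr)\le2
\qquad\text{for all }s\in\Z_N\setminus\{0\}.
\end{equation}

\emph{Shifts.} For $h\in H$, let $h_*:\Z_N^a\to\Z_N^k$ be the linear map with
$h_*e_i=e_{h(i)}$, where $e_0=0$. Say that $\xi$ \emph{serves} $w\in\Z_N^a$ if $\xi$
is good for $h_*w$ for every $h\in H$. By Lemma~\ref{lem:riesz}, a uniformly random
$\xi$ fails to serve a given $w$ with probability at most
\[
|H|\,J\sqrt2\,(k+1)\lambda^k\le32\sqrt2\,(k+1)^2(1.1\lambda)^k\le\frac12,
\]
because $1.1\lambda<1$ and $k$ is large. There are $2^{a\nu}$ points $w$. If we take
$a\nu+1$ independent random shifts, the expected number of points served by none of
them is at most $1/2$. So we can fix a list of $a\nu+1$ shifts such that every $w$
is served by one of them. Let $\xi(w)$ be the first shift in the list that serves
$w$.

\emph{The colouring.} Colour $w$ by $\xi(w)$ together with the residues
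\[
\bigl\lfloor4k\,\Phi_{\xi(w)}(h_*w)\bigr\rfloor\bmod12k\qquad(h\in H).
\]
Let $x,s,X,h$ be as in the statement, and suppose that the points $x+se_i$,
$i\in X$, have the same colour. In particular, they have the same shift $\xi$. Put
$y=h_*x$. The images of these points under $h_*$ are
$y,\ y+se_1,\dots,y+se_k$. Since $y$ is among the images, $\xi$ is good for $y$.

Since the residues agree, each difference $\Phi_\xi(y+se_l)-\Phi_\xi(y)$ is at
distance less than $1/(4k)$ from $3\Z$. Their sum over $l\in[k]$ is therefore at
distance less than $1/4$ from $3\Z$. This contradicts \eqref{eq:gap}.
\end{proof}

Call a map $g$ on $[a]$ \emph{balanced} if it takes each value at most $a/2$ times.
Call a colouring $\chi$ of $\Z_N^a$ \emph{balanced} if the map
$i\mapsto\chi(x+se_i)$ is balanced for every $x$ and every $s\ne0$.

\begin{lemma}\label{lem:balanced}
For $a=\lceil4(k+1)\log(k+1)\rceil$, there is a balanced colouring of $\Z_N^a$ with
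$R$ colours, where $\log R=O(k\log k)$.
\end{lemma}

\begin{proof}
Fix $X\subseteq[a]$ with $|X|\ge a/2$. A uniformly random map
$[a]\to\{0,\dots,k\}$ fails to map $X$ onto $\{0,\dots,k\}$ with probability at most
\[
(k+1)e^{-a/(2(k+1))}\le e^{-a/(4(k+1))}.
\]
So $4(k+1)$ independent random maps all fail with probability at most
$e^{-a}<2^{-a}$. By a union bound, there is a family $H$ of at most $4(k+1)$ maps
such that every such $X$ is mapped onto $\{0,\dots,k\}$ by a member of $H$. The
colouring from Lemma~\ref{lem:colour} is then balanced, and it uses at most
$(a\nu+1)(12k)^{4(k+1)}=\exp(O(k\log k))$ colours.
\end{proof}

The next lemma reduces the number of colours. Its union bound runs over colour
patterns and not over corners, so its cost does not depend on $N$.

\begin{lemma}\label{lem:two}
Suppose $\chi:\Z_N^a\to[R]$ is balanced, where $R\ge2$. Let $b$ be a positive
integer and put $T=\lceil\log_2(2b)\rceil$. If $b\ge8aT\log R$, then $\Z_N^b$ has a
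$2$-colouring with no monochromatic corner.
\end{lemma}

\begin{proof}
Choose maps $p_1,\dots,p_T:[b]\to[a]$ and $F:[R]^T\to\{0,1\}$ independently and
uniformly at random. Fix balanced maps $g_1,\dots,g_T:[a]\to[R]$ and put
\[
Z_i=\bigl(g_1(p_1(i)),\dots,g_T(p_T(i))\bigr)\qquad(i\in[b]).
\]
The $Z_i$ are independent of each other and of $F$. Each takes any given value with
probability at most $2^{-T}\le1/(2b)$.

Reveal the pairs $(Z_i,F(Z_i))$ in order. Given the earlier pairs, $Z_i$ differs from
$Z_1,\dots,Z_{i-1}$ with probability at least $1/2$, and in that case $F(Z_i)$ is a
fresh uniform bit. So $F(Z_i)$ takes any prescribed value with conditional
probability at most $3/4$. Hence
\[
\Pr\bigl(F(Z_1)=\dots=F(Z_b)\bigr)\le2(3/4)^b .
\]
There are at most $R^{aT}$ choices of $(g_1,\dots,g_T)$, and
$2R^{aT}(3/4)^b<R^{2aT}e^{-b/4}\le1$. So we can fix $p_1,\dots,p_T$ and $F$ such that
$i\mapsto F(Z_i)$ is non-constant for \emph{every} choice of balanced
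$g_1,\dots,g_T$.

Let $P_t:\Z_N^b\to\Z_N^a$ be the linear map with $P_te_i=e_{p_t(i)}$. Colour
$w\in\Z_N^b$ by
\[
F\bigl(\chi(P_1w),\dots,\chi(P_Tw)\bigr).
\]
Given $x\in\Z_N^b$ and $s\ne0$, the maps $g_t(l)=\chi(P_tx+se_l)$ are balanced. For
these maps, the colour of $x+se_i$ is exactly $F(Z_i)$. So the corner is not
monochromatic.
\end{proof}

\begin{lemma}\label{lem:power}
Let $R\ge2$. If $\Z_N^b$ has an $R$-colouring $\chi$ with no monochromatic corner,
then $G(b,r)\ge r^{\nu/(2\log_2R)}$ for all $r\ge R$.
\end{lemma}

\begin{proof}
Let $t=\lfloor\log_Rr\rfloor\ge\frac12\log_Rr$. Colour $y\in\Z^b$ by
$\bigl(\chi(\lfloor y/N^j\rfloor\bmod N)\bigr)_{0\le j<t}$, with the floor taken in
each coordinate. This uses at most $r$ colours. If $0<s<N^t$, write $s=N^js'$ with
$0\le j<t$ and $N\nmid s'$. Then
\[
\lfloor(x+se_i)/N^j\rfloor=\lfloor x/N^j\rfloor+s'e_i\qquad(i\in[b]),
\]
so the $j$th component of the colour is not constant on the corner. Hence
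$G(b,r)\ge N^t\ge r^{\nu/(2\log_2R)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Let $m$ be large and put $b=\lfloor m/2\rfloor$. By
Proposition~\ref{prop:transfer}(b) and monotonicity, $\I(m,r)\ge G(b,r)$.

(a) Put $k=\lfloor\eta\sqrt b/(\log b)^{3/2}\rfloor$, where $\eta>0$ is a small
absolute constant. Take $a$ and $R$ from Lemma~\ref{lem:balanced}. With
$T=\lceil\log_2(2b)\rceil$, there is an absolute constant $C$ such that
\[
8aT\log R\le Ck^2(\log b)^3\le C\eta^2b .
\]
This is at most $b$ if $\eta$ is small enough. Lemma~\ref{lem:two} then gives a
$2$-colouring of $\Z_N^b$ with no monochromatic corner, and Lemma~\ref{lem:power}
gives $G(b,r)\ge r^{\nu/2}$ for all $r\ge2$. Finally,
$\nu/2\ge\exp(c\sqrt m/(\log m)^{3/2})$ for a suitable $c>0$.

(b) Put $k=b-1$. Apply Lemma~\ref{lem:colour} with $a=b$ and with $H$ consisting of
one bijection $[b]\to\{0,\dots,k\}$. This gives a colouring of $\Z_N^b$ with no
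monochromatic corner, using at most $12k(b\nu+1)\le2^k$ colours. For $r\ge2^m$,
Lemma~\ref{lem:power} gives $G(b,r)\ge r^{\nu/(2k)}\ge r^{\exp(cm)}$ for a suitable
$c>0$.
\end{proof}

\end{document}
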